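\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Dense sets containing progressions of any large size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $1<p<\infty$, $p\neq2$, and let $d\geq2$. We prove that every measurable subset of $\R^d$ of positive upper Banach density contains three-term arithmetic progressions whose gap has any sufficiently large $\ell^p$ length. Cook, Magyar and Pramanik had proved this for $d$ large in terms of $p$. Our ranges of $p$ and $d$ are optimal.

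We deduce the result from a theorem on planar progressions whose gap lies on a dilate of a given analytic curve. It also follows that an analytic norm fails to have this property if and only if it is Euclidean.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The theorems of Roth and Szemer\'edi \cite{Sz} say that a dense set of integers cannot avoid arithmetic progressions. In Euclidean space there are several notions of size, and one would like to know which patterns each of them forces.

Hausdorff measures say little about progressions. Molter and Yavicoli \cite{MY} built, for any dimension function $h$, a perfect set of $h$-measure zero containing all finite polynomial patterns. On the other hand, by work of Keleti \cite{Kel}, Maga \cite{Mag} and Yavicoli \cite{Yav}, there are compact sets of full dimension without three-term progressions. Positive Lebesgue measure forces small copies of every finite pattern. For infinite patterns there is the similarity conjecture of Erd\H{o}s, which we do not address (see \cite{IY} for recent progress).

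For a set of positive density the question is which \emph{sizes} of a finite pattern must occur. Furstenberg, Katznelson and Weiss \cite{FKW} and Falconer and Marstrand \cite{FM} showed that such a set in the plane realizes all large distances. Bourgain \cite{Bou} extended this to non-degenerate simplices with $d$ vertices in $\R^d$. He also showed that it fails for three-term progressions, in every dimension: a union of thin annuli misses arbitrarily large gap lengths. This example underlies the density bounds of Falconer, Kova\v{c} and Yavicoli \cite{FKY} and of Kova\v{c} and Santos Sep\v{c}i\'c \cite{KS}.

Bourgain's example uses the parallelogram law. Cook, Magyar and Pramanik \cite{CMP} discovered that the obstruction disappears if the gap is measured in the $\ell^p$ norm with $1<p<\infty$, $p\ne2$, provided that $d$ is large in terms of $p$. Their method was extended to corners in \cite{DKR} and to longer progressions in the unit cube in \cite{DK}. It controls the count of progressions by a Gowers norm associated with the surface measure of the sphere, and the estimate for this norm requires high dimension. As far as we know, the low dimensional cases, and in particular the plane, have remained open.

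In this paper we settle all of them. We prove that \emph{if $d\ge2$ and $1<p<\infty$, $p\neq2$, then every measurable $E\subseteq\R^d$ of positive upper Banach density contains, for each sufficiently large $\lambda$, a progression $x,x+t,x+2t$ with $\|t\|_p=\lambda$} (Corollary \ref{cor-lp}). This is false for $p\in\{1,2,\infty\}$ and for $d=1$. We also show that \emph{among norms that are analytic away from the origin, the statement fails only for those given by an inner product} (Corollary \ref{cor-analytic}). Both results hold for any three collinear points in place of a progression. They follow from a theorem in which the gap is confined to the dilates of an arbitrarily short analytic arc that is not invariant under an affine flow (Theorem \ref{teo-curve}).

The main step is to show that the number of progressions with gap on a curve changes little when the curve is translated slightly, uniformly over all sets (Theorem \ref{teo-cont}). No estimate of the form ``high frequencies contribute little'' is available, because the count is invariant under modulations. We show that a failure of continuity produces three vector fields, the local frequencies of the three functions, which approximately solve a linear system along the curve. From these we extract an exact measurable solution, prove that it is differentiable on a large set, and conclude that the curve is invariant under an affine flow.

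Several ingredients come from earlier work. The comparison of lacunary scales is due to Bourgain \cite{Bou}, and smoothing the measure rather than the set is the idea of \cite{CMP}. The passage to local frequencies and a sublevel set problem follows Christ \cite{Chr} and Christ, Durcik and Roos \cite{CDR}. We use dual functions as in \cite{Pel}, and the frequency decomposition of Lacey and Thiele \cite{LT}. Lemma \ref{lem-lip} is a relative of the differentiability of fields of bounded deformation \cite{Haj}.

Section \ref{sec-system} treats the linear system, Section \ref{sec-count} the continuity of the count, and Section \ref{sec-density} the applications.

\section{Definitions and notations}

We write $|E|$ for Lebesgue measure, $\e(t)=e^{2\pi it}$ and $\widehat f(\xi)=\int f(y)\e(-\xi\cdot y)\,dy$. If $\mu$ is a measure (or an integrable function) and $r>0$, then $\mu_r$ is its image under $t\mapsto rt$. The notations $X\lesssim Y$ and $X=O(Y)$ mean $|X|\le CY$, and $X\asymp Y$ means $X\lesssim Y\lesssim X$. The constants may depend on the data fixed below.

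The \emph{upper Banach density} of a measurable set $E\subseteq\R^d$ is
\[
\limsup_{R\to\infty}\ \sup_{x}\ R^{-d}\,|E\cap(x+[0,R]^d)|.
\]
Its positivity does not depend on the choice of linear coordinates.

We fix $v\in\R\setminus\{0,1\}$ and put
\[
(v_0,v_1,v_2)=(0,1,v),\qquad (c_0,c_1,c_2)=(v-1,-v,1).
\]
Then
\begin{equation}\label{eq-c}
\sum c_j=\sum c_jv_j=0,\qquad \sum c_jv_j^2=v(v-1).
\end{equation}

\begin{definition}
A \emph{progression with gap $t$} is a triple $x,x+t,x+vt$; the arithmetic case is $v=2$. A norm on $\R^d$ has the \emph{progression property} if every measurable set of positive upper Banach density contains, for every sufficiently large $\lambda$, a progression whose gap has norm $\lambda$.
\end{definition}

\begin{definition}
A regular real analytic arc $\gamma$ in $\R^2$ is \emph{exceptional} if there are a $2\times2$ matrix $A$ and a vector $b$, not both zero, such that
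\[
(A\gamma+b)\cdot\gamma'\equiv0 .
\]
\end{definition}

This says that a non-zero affine vector field, namely $Az+b$ rotated by a right angle, is tangent to the arc. The notion does not depend on the linear coordinates. Segments and arcs of conics are exceptional. By analyticity, a subarc of a non-exceptional arc is non-exceptional.

From now on $\gamma$ is a fixed non-exceptional arc. After passing to a subarc, we assume that it is parametrized by arc length on a neighbourhood of a compact interval $I$, that its curvature $\kappa$ does not vanish, and that its tangent turns by less than $\pi/2$. We write $T=\gamma'$ and let $n$ be the unit normal, so that $T'=\kappa n$ and $n'=-\kappa T$. We will use the following elementary facts.

\begin{remark}\label{rem-chord}
The map $(\theta,\tilde\theta)\mapsto\gamma(\tilde\theta)-\gamma(\theta)$ is injective off the diagonal. Its length and its Jacobian are both $\asymp|\theta-\tilde\theta|$, and $n(\theta)\cdot(\gamma(\tilde\theta)-\gamma(\theta))=O(|\theta-\tilde\theta|^2)$.
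\end{remark}

Fix a smooth $\chi\ge0$ supported in $I$ with $\int\chi=1$, and let $\sigma$ be the image of $\chi(\theta)d\theta$ under $\gamma$. For a finite measure $\mu$ on $\R^2$ define
\[
\Lambda_\mu(f_0,f_1,f_2)=\iint f_0(x)f_1(x+t)f_2(x+vt)\,d\mu(t)\,dx ,
\]
and write $\Lambda_\mu(f)=\Lambda_\mu(f,f,f)$. Given $(x,\theta)$, we always write $y_j=x+v_j\gamma(\theta)$. The change of variables $(x,\theta)\mapsto(y_j,\theta)$ preserves measure.

Apart from standard real analysis, we use two results.
\begin{itemize}
\item Convolution with a smooth compactly supported density on a planar curve of non-vanishing curvature maps $L^{3/2}$ to $L^3$ \cite{Lit}.
\item For each $\delta>0$ there is $K$ such that every subset of $\{0,\dots,K-1\}^2$ with at least $\delta K^2$ elements contains points $(l,m)$, $(l+k,m)$, $(l,m+k)$ with $k\neq0$ \cite{AS}.
\end{itemize}

\section{A linear system along the curve}\label{sec-system}

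Fix $M\ge1$. Let $\eta=(\eta_0,\eta_1,\eta_2)$ be a triple of Borel maps from $\R^2$ to $\overline B(0,M)$, and let $\eps\ge0$. We denote by $\E_\eps(\eta)$ the set of $(x,\theta)\in\overline B(0,M)\times I$ for which there is a real $s$, with $1/M\le|s|\le M$, such that
\begin{equation}\label{eq-system}
|\eta_k(y_k)-\eta_j(y_j)-(v_k-v_j)\,s\,n(\theta)|\le\eps\qquad\text{for all }j,k.
\end{equation}
The goal of this section is to show that $\E_\eps(\eta)$ is uniformly small as $\eps\to0$.

\subsection{Regularity of solutions}

In this subsection we fix $j\neq k$, put $\ell=v_k-v_j$, and describe subsets of $\E_\eps(\eta)$ in the coordinates $(y,\theta)$, where $y=y_j$. Given $\E\subseteq\E_\eps(\eta)$, let $U_y=\{\theta:(y,\theta)\in\E\}$. We say that two distinct points $z,\tilde z$ are \emph{linked} if
\[
z+\ell\gamma(\theta)=\tilde z+\ell\gamma(\tilde\theta)\quad\text{for some }\theta\in U_z,\ \tilde\theta\in U_{\tilde z}.
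\]
In that case, eliminating $\eta_k$ from \eqref{eq-system} shows that $\eta_j(z)-\eta_j(\tilde z)$ is within $2\eps$ of $\ell(\tilde s\,n(\tilde\theta)-s\,n(\theta))$. By Remark \ref{rem-chord},
\begin{equation}\label{eq-link}
|(\eta_j(z)-\eta_j(\tilde z))\cdot(z-\tilde z)|\le C|z-\tilde z|^2+2\eps|z-\tilde z|.
\end{equation}

The first lemma gives a weak continuity property that does not deteriorate as $\eps\to0$.

\begin{lemma}\label{lem-conc}
Given $\delta>0$, there are $c,L>0$ with the following property. Let $1/\rho\in\N$, let $\eps\le\rho$, and let $\E\subseteq\E_\eps(\eta)$ have measure at least $\delta$. Then there is $\tilde\eta:\R^2\to\overline B(0,M)$, constant on each square of the grid of side $\rho^2$, such that $|\eta_j(y)-\tilde\eta(y)|\le L\rho$ for all $(y,\theta)$ in a subset of $\E$ of measure at least $c$.
\end{lemma}

\begin{proof}
Constants may depend on $\delta$. Discarding at most half of $\E$, we may assume that each non-empty $U_y$ has measure $\gtrsim1$.

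Split $I$ into $O(1/\rho)$ intervals of length at most $\rho$. By Cauchy--Schwarz, the triples $(y',\theta,\tilde\theta)$ such that $|\theta-\tilde\theta|\le\rho$ and both $(y'-\ell\gamma(\theta),\theta)$ and $(y'-\ell\gamma(\tilde\theta),\tilde\theta)$ lie in $\E$ have measure $\gtrsim\rho$. This remains true if we also require $|\theta-\tilde\theta|\gtrsim\rho$, with a small constant. By Remark \ref{rem-chord}, the linked pairs at distance $\asymp\rho$ have measure $\gtrsim\rho^2$.

By Cauchy--Schwarz again, the triples $(y,z,z')$ in which $y$ is linked to both $z$ and $z'$, at distance $\asymp\rho$, have measure $\gtrsim\rho^4$. Those whose angle at $y$ has sine less than $\alpha$ have measure $O(\alpha\rho^4)$. We discard them, for a small constant $\alpha$. If $y$ lies in a given square $S$ of the grid of side $\rho$, then $(z,z')$ lies in a set of measure $O(\rho^4)$. Hence we can choose $z_S,z'_S$ so that the sets
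\[
Y_S=\{y\in S:(y,z_S,z_S')\text{ is one of the remaining triples}\}
\]
satisfy $\sum_S|Y_S|\gtrsim1$.

Let $y,\tilde y\in Y_S$ with $|y-\tilde y|\le2\rho^2$, and let $z\in\{z_S,z_S'\}$. Subtract the instances of \eqref{eq-link} for $(y,z)$ and $(\tilde y,z)$. As $\eta_j$ is bounded, we get
\[
(\eta_j(y)-\eta_j(\tilde y))\cdot(y-z)=O(\rho^2).
\]
The two vectors $y-z$ have length $\asymp\rho$ and are uniformly transversal, so $\eta_j(y)-\eta_j(\tilde y)=O(\rho)$. On each square of side $\rho^2$ that meets $\bigcup Y_S$, let $\tilde\eta$ be one of the values taken there by $\eta_j$ on $\bigcup Y_S$. Since $|U_y|\gtrsim1$ on this union, the lemma follows.
\end{proof}

For exact solutions we can say much more. By a \emph{rigid field} we mean an affine map $R:\R^2\to\R^2$ with antisymmetric linear part. It satisfies $(R(z)-R(z'))\cdot(z-z')=0$.

\begin{lemma}\label{lem-lip}
Let $\E=\E_0(\eta)$ and $Y=\{y:|U_y|>0\}$. There are countably many Lipschitz maps such that, at almost every point of $Y$, $\eta_j$ agrees with one of them.
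\end{lemma}

\begin{proof}
Let $y\in Y$ be a point of approximate continuity of $\eta_j$ and a Lebesgue point of the $L^1(\R)$-valued map $z\mapsto\mathbf 1_{U_z}$. Almost every point of $Y$ is of this kind.

\smallskip
\noindent{\bf Claim 1.} \emph{There is $m\in\N$ such that, for each $\rho<1/m$, some rigid field $R_{y,\rho}$ satisfies $|\eta_j-R_{y,\rho}|\le m\rho$ on at least nine tenths of $B(y,\rho)$.}

The set of directions $V=\{\pm T(\theta):\theta\in U_y\}$ has positive measure. Let $u$ be one of its density points. Let $w_0,w_1,w_2$ be independent and uniform in the unit disc, and put $p_i=w_i+iDu$, where $D$ is large. The direction of each side of the triangle $p_0p_1p_2$ is within $O(1/D)$ of $\pm u$, and its law has density $O(D)$. We can therefore fix $D$, and then $\alpha>0$, such that with probability at least $0.95$ all three directions lie in $V$ and the angle at $p_0$ has sine at least $\alpha$. Constants may now depend on $D$ and $\alpha$.

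Put $z_i=y+\rho p_i$. Let $z,\tilde z$ be two of these points, and consider the event that the direction of $z-\tilde z$ is $\pm T(\theta_*)$ for some $\theta_*\in U_y$. On this event, if $\rho$ is small, there is a unique pair $\theta,\tilde\theta=\theta_*+O(\rho)$ with $z-\tilde z=\ell(\gamma(\tilde\theta)-\gamma(\theta))$. The law of $(z,\tilde z)$ has density $O(\rho^{-4})$. By Remark \ref{rem-chord}, the law of $(z,\theta)$ has density $O(\rho^{-2})$, and it is supported where $|z-y|\lesssim\rho$. Thus the probability that $\theta\in U_y\setminus U_z$ is
\[
\lesssim\rho^{-2}\int_{B(y,C\rho)}|U_y\setminus U_z|\,dz\longrightarrow0\qquad(\rho\to0).
\]
The probability that $\theta\notin U_y$ also tends to zero. To see this, approximate $\mathbf 1_{U_y}$ in $L^1$ by a continuous function, and use that $\theta$ and $\theta_*$ have bounded densities and differ by $O(\rho)$. The same applies to $(\tilde z,\tilde\theta)$.

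So, for small $\rho$, with probability at least $0.9$ the three points are pairwise linked and the angle condition holds. Fix $z_1,z_2$ for which this happens for at least nine tenths of the points $z_0\in B(y,\rho)$. Let $R$ be the rigid field such that $R(z_1)=\eta_j(z_1)$ and $\eta_j(z_2)-R(z_2)$ is parallel to $z_2-z_1$. By \eqref{eq-link}, $\eta_j(z_2)-R(z_2)=O(\rho)$. For the points $z_0$ above, \eqref{eq-link} then gives
\[
(\eta_j(z_0)-R(z_0))\cdot(z_0-z_i)=O(\rho^2),\qquad i=1,2.
\]
Hence $\eta_j(z_0)-R(z_0)=O(\rho)$, which proves Claim 1.

\smallskip
Let $Y_m$ be the set of points $y$ as above for which Claim 1 holds with the value $m$.

\smallskip
\noindent{\bf Claim 2.} \emph{If $y,y'\in Y_m$ and $|y-y'|<1/(2m)$, then}
\[
|(\eta_j(y)-\eta_j(y'))\cdot(y-y')|\le Cm|y-y'|^2,
\]
\emph{with $C$ an absolute constant.}

An affine map bounded by $\lambda$ on half of a disc is $O(\lambda)$ on the whole disc. It follows that $R_{y,\rho}-R_{y,\rho/2}=O(m\rho)$ on $B(y,\rho/2)$. By approximate continuity it also follows that $R_{y,\rho}(y)\to\eta_j(y)$ as $\rho\to0$. Summing over dyadic scales, we obtain $R_{y,\rho}(y)=\eta_j(y)+O(m\rho)$.

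Take $\rho=|y-y'|$. In the same way, $R_{y,2\rho}-R_{y',\rho}=O(m\rho)$ on $B(y',\rho)$. So $\eta_j$ is within $O(m\rho)$ of the single rigid field $R_{y,2\rho}$ at both $y$ and $y'$. This proves Claim 2.

\smallskip
We finish with the change of variables of Minty \cite{Min}. Let $Y'\subseteq Y_m$ have diameter less than $1/(2m)$, and put $H(y)=\eta_j(y)+(Cm+1)y$. By Claim 2, $H$ is injective on $Y'$ and its inverse is $1$-Lipschitz. Extend this inverse to a Lipschitz map $P:\R^2\to\R^2$. By the area formula, $P$ sends the set where it has no invertible derivative to a null set. The remaining set is a countable union of sets $Z_i$ on which $P$ is bilipschitz \cite[3.2.2, 3.2.3]{Fed}. The sets $P(Z_i\cap H(Y'))$ cover almost all of $Y'$. On each of them $H$, and hence $\eta_j$, is Lipschitz, and so extends to a Lipschitz map on $\R^2$.
\end{proof}

\subsection{The system has no large set of solutions}

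We can now use the hypothesis on the arc.

\begin{theorem}\label{teo-system}
For every $M\geq1$ we have $\sup_\eta|\E_\eps(\eta)|\to0$ as $\eps\to0$.
\end{theorem}

\begin{proof}
Suppose that $\eps_i\to0$ and $|\E_{\eps_i}(\eta^i)|\gtrsim1$.

\smallskip
\noindent{\bf Claim.} \emph{There is a triple $\eta$ with $|\E_0(\eta)|>0$.}

Let $\nu_i$ be the image of Lebesgue measure on $\E_{\eps_i}(\eta^i)$ under
\[
(x,\theta)\mapsto(x,\theta,\eta^i_0(y_0),\eta_1^i(y_1),\eta_2^i(y_2)).
\]
Passing to a subsequence, $\nu_i$ converges weakly to a non-zero measure $\nu$. Its marginal in $(x,\theta)$ is at most Lebesgue measure. It is supported on points $(x,\theta,a_0,a_1,a_2)$ with $a_k-a_j=(v_k-v_j)s\,n(\theta)$ for some $s$ with $1/M\le|s|\le M$.

Fix $j$, and let $\mu_i$ and $\mu$ be the images of $\nu_i$ and $\nu$ in the variables $(y,a)=(y_j,a_j)$. We can write $d\mu=d\mu_y(a)\,dy$, with $\mu_y$ of mass at most $|I|$. We show that $\mu_y$ is purely atomic for almost every $y$.

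If not, there is a compact set $K$ with $\mu(K)=2\delta>0$ such that $\mu_y(\{a\})=0$ for all $(y,a)\in K$. Let $c,L$ be given by Lemma \ref{lem-conc} for this $\delta$, and choose an open set $O\supseteq K$ with $\mu(\overline O\setminus K)<c/2$. For large $i$ we have $\mu_i(O)\ge\delta$. Fix $\rho$, and apply the lemma to the part of $\E_{\eps_i}(\eta^i)$ that is mapped into $O$. Only finitely many squares are involved, so along a subsequence the functions $\tilde\eta^i$ converge uniformly to some $\tilde\eta$. The grid lines are $\mu$-null, and so weak convergence gives
\[
\mu\big(\overline O\cap\{|a-\tilde\eta(y)|\le2L\rho\}\big)\ge c .
\]
Writing $K_y$ for the section of $K$, we obtain
\[
\frac c2\le\int\sup_{b}\mu_y\big(K_y\cap\overline B(b,2L\rho)\big)\,dy .
\]
The measure $\mu_y$ has no atoms in $K_y$, so the right side tends to $0$ with $\rho$ by dominated convergence. This is a contradiction.

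The atoms of the measures $\mu_y$ lie on countably many graphs of Borel maps. Hence there are Borel maps $\eta_0,\eta_1,\eta_2$ such that the set where $a_j=\eta_j(y_j)$ for all $j$ has positive $\nu$-measure. Projecting to $(x,\theta)$ proves the Claim.

\smallskip
By Lemma \ref{lem-lip}, applied to each $j$, there are Lipschitz maps, still called $\eta_j$, that satisfy \eqref{eq-system} with $\eps=0$ on a set $\E$ of positive measure. On $\E$ we have
\[
\eta_2(x+v\gamma(\theta))-v\,\eta_1(x+\gamma(\theta))+(v-1)\eta_0(x)=0 .
\]
At almost every point of $\E$ the derivatives $A_j=D\eta_j(y_j)$ exist, and the derivative of the left side vanishes. Differentiating in $x$ and in $\theta$ gives
\[
A_2-vA_1+(v-1)A_0=0,\qquad (A_2-A_1)T=0 .
\]
Since $v\ne1$, it follows that $A_1T=A_0T$.

Fix $x$ for which all this holds on a set $U$ of values of $\theta$ of positive measure. Then $A=A_0$ is a fixed matrix. The Lipschitz function $g(\theta)=\eta_1(x+\gamma(\theta))-\eta_0(x)$ satisfies $g'=AT$ and $g=sn$ on $U$, where $s=g\cdot n\neq0$. So, almost everywhere on $U$,
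\[
AT=s'n-\kappa sT .
\]
In particular $s$ agrees almost everywhere on $U$ with the analytic function $\tilde s=-(T\cdot AT)/\kappa$. Therefore $(\tilde sn)'=A\gamma'$ on a set of positive measure, and hence everywhere. Integrating, $\tilde sn=A\gamma+b$ for some vector $b$. As $\tilde s\not\equiv0$, the pair $(A,b)$ is not zero. But $(A\gamma+b)\cdot\gamma'\equiv0$, so $\gamma$ is exceptional, contrary to our assumption.
\end{proof}

\section{Continuity of the count of progressions}\label{sec-count}

In this section we show that $\Lambda_\sigma$ is stable under small translations of $\sigma$. Fix a Schwartz function $\Phi$ on $\R^2$ such that $\widehat\Phi=1$ on $B(0,1)$ and $\widehat\Phi=0$ outside $B(0,2)$. Let $\widehat\psi(\zeta)=\widehat\Phi(\zeta)-\widehat\Phi(2\zeta)$, and put
\[
\Lambda^N=\Lambda_{\sigma*\psi_{1/N}} .
\]
The Fourier transform of $\sigma*\psi_{1/N}$ is supported in $N/2\le|\zeta|\le2N$.

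\subsection{One scale of frequencies}

On a short piece of the curve, a progression is almost parallel to the tangent line. The following lemma will convert information on lines into information on squares. For a unit vector $u$, let
\[
\M_u(\phi)=\int_\R\sup_{\xi\in\R}\Big|\int_\R\phi(au+bu^\perp)\,\e(-\xi a)\,da\Big|\,db .
\]

\begin{lemma}\label{lem-lines}
For every $\delta>0$ there is $c>0$ such that, if $\phi$ is supported in $[0,1]^2$, $|\phi|\le1$ and $\int_{S^1}\M_u(\phi)\,du\ge\delta$, then $\|\widehat\phi\|_\infty\ge c$.
\end{lemma}

\begin{proof}
Choose measurable functions $\xi_u(b)\in\R$ and $\alpha_u(b)$, with $|\alpha_u|=1$, for $|b|\le2$, so that the functions defined on $[0,1]^2$ by
\[
D_u(au+bu^\perp)=\alpha_u(b)\,\e(\xi_u(b)a)
\]
satisfy $\langle\phi,D_u\rangle\ge\M_u(\phi)/2$. Let $\omega>0$. Call $b$ \emph{popular} for $u$ if $\xi_u(b)$ lies in an interval $[m,m+1)$, $m\in\Z$, whose preimage under $\xi_u$ has measure greater than $\omega$. Write $D_u=D'_u+D''_u$, where $D'_u$ is supported on the popular lines and $D_u''$ on the others.

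\smallskip
\noindent{\bf Claim 1.} \emph{$\int_{S^1}\M_{u'}(D''_u)\,du'\to0$ as $\omega\to0$, uniformly in $u$ and $\phi$.}

We omit the subscript $u$, and set $\alpha=0$ at popular points and outside $[-2,2]$. In the coordinates $(a,b)$, the lines with direction $u'$ are $a=a_0+\tau b$. The directions with $|\tau|>H$ contribute $O(1/H)$, so we may assume $|\tau|\le H$ and $|a_0|\le 2+2H$, with $H$ fixed. Put
\[
g_{a_0,\tau}(b)=\alpha(b)\,\e\big(\xi(b)(a_0+\tau b)\big).
\]
The indicator of an interval of length at most $4$ has Fourier transform bounded in $L^{4/3}$. Hence $\M_{u'}(D'')\lesssim\int\|\widehat{g_{a_0,\tau}}\|_4\,da_0$, and it suffices to show that $\iint\|\widehat{g_{a_0,\tau}}\|_4^4\,da_0\,d\tau$ is small.

Majorize the range of $(a_0,\tau)$ by a non-negative function whose Fourier transform is supported in $[-1,1]^2$, and expand the fourth power. The integral is then $\lesssim_H|Q|$, where $Q$ is the set of $(b,h,h')$ such that $b$, $b+h$, $b+h'$, $b+h+h'$ are not popular, and the values $\xi^0,\xi^1,\xi^2,\xi^3$ of $\xi$ at these points satisfy
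\[
|\xi^0-\xi^1-\xi^2+\xi^3|\le1,\qquad |b\xi^0-(b+h)\xi^1-(b+h')\xi^2+(b+h+h')\xi^3|\le1 .
\]
These inequalities imply
\begin{equation}\label{eq-quad}
\xi^3=\xi^1+\xi^2-\xi^0+O(1),\qquad h'(\xi^1-\xi^0)+h(\xi^2-\xi^0)=O(1).
\end{equation}

Suppose that $|Q|\ge q$, and let constants depend on $q$. Fix $b$ such that the section of $Q$ contains a set $\Gamma$ of measure $\gtrsim1$ on which $|h|,|h'|\gtrsim1$. With $m(h)=(\xi(b+h)-\xi(b))/h$, we have $m(h)+m(h')=O(1)$ on $\Gamma$. By Cauchy--Schwarz there is $h'_0$ such that
\[
\Gamma'=\{(h,h')\in\Gamma:(h,h_0')\in\Gamma\}
\]
has measure $\gtrsim1$. Put $m_0=-m(h_0')$. On $\Gamma'$ we have $m(h)=m_0+O(1)$ and $m(h')=-m_0+O(1)$. By \eqref{eq-quad},
\[
\xi(b+h+h')=\xi(b)+m_0(h-h')+O(1).
\]
Now $\Gamma'$ contains two points with the same value of $h+h'$ whose values of $h-h'$ differ by $\gtrsim1$. Thus $m_0=O(1)$. It follows that $\xi(b+h)=\xi(b)+O(1)$ for a set of $h$ of measure $\gtrsim1$. As the points $b+h$ are not popular, $\omega\gtrsim1$. This proves Claim 1.

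\smallskip
Since $|\langle D''_u,D''_{u'}\rangle|\le\M_{u'}(D''_u)$, Claim 1 allows us to fix $\omega=\omega(\delta)$ so that $\|\int D''_u\,du\|_2\le\delta/4$. Then $\int|\langle\phi,D'_u\rangle|\,du\ge\delta/4$, and the lemma follows from the next claim.

\smallskip
\noindent{\bf Claim 2.} \emph{For fixed $\omega$, $\int|\langle\phi,D'_u\rangle|\,du\to0$ uniformly as $\|\widehat\phi\|_\infty\to0$.}

Let $\lambda$ be the measure with density $|\widehat\phi|^2+|\nabla\widehat\phi|^2$. Because $\phi$ is supported in the unit square, $\lambda$ has mass $O(1)$ and density $O(\|\widehat\phi\|_\infty^2)$. Let $\Sigma_{u,m}$ be the strip $\{m\le\xi\cdot u\le m+1\}$. By the Sobolev inequality on $[m,m+1]$ and Plancherel's theorem in $b$, the lines with $\xi_u(b)\in[m,m+1)$ contribute $O(\lambda(\Sigma_{u,m})^{1/2})$ to $\langle\phi,D_u'\rangle$. At most $4/\omega$ values of $m$ occur. Finally, for every $R\geq1$,
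\[
\int_{S^1}\sup_m\lambda(\Sigma_{u,m})^2\,du\lesssim\iint\frac{d\lambda(\xi)\,d\lambda(\xi')}{1+|\xi-\xi'|}\lesssim R^2\|\widehat\phi\|_\infty^2+\frac1R .
\]
This proves Claim 2.
\end{proof}

We write $\|\nabla f\|$ for the total variation of $f$. Recall that $\|f(\cdot+h)-f\|_1\le|h|\,\|\nabla f\|$ and $|\xi||\widehat f(\xi)|\lesssim\|\nabla f\|$.

\begin{theorem}\label{teo-one}
Fix a square $B\subseteq\R^2$ and $K\ge1$. Then $\Lambda^N(f_0,f_1,f_2)\to0$ as $N\to\infty$, uniformly over functions supported in $B$ with $|f_j|\le1$ and $\|\nabla f_j\|\le KN$.
\end{theorem}

\begin{proof}
Suppose that $|\Lambda^N(f_0,f_1,f_2)|\gtrsim1$ along a sequence of values of $N$. In this proof all constants are independent of $N$. We call $f$ \emph{admissible} if it is supported in $B$, $|f|\le1$ and $\|\nabla f\|\lesssim N$. Divide $B$ into squares $S$ of side $w\asymp N^{-2/3}$. Fix smooth compactly supported probability densities $\beta$ on $\R^2$ and $\beta_1$ on $\R$.

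\smallskip
\noindent{\bf Claim 1.} \emph{If $f_0,f_1,f_2$ are admissible and $|\Lambda^N(f_0,f_1,f_2)|\gtrsim1$, then for each $j$ there are $\gtrsim w^{-2}$ squares $S$ with $\sup_\xi|\widehat{f_j\mathbf 1_S}(\xi)|\gtrsim|S|$.}

Put $\ell_k=v_k-v_j$. The measure $\sigma*\psi_{1/N}$ is a superposition of translates of $\sigma$ with bounded total weight. So there are translates $g_k$ of the $f_k$, with $g_j=f_j$, such that
\[
\Big|\iint\chi(\theta)\prod_kg_k(y+\ell_k\gamma(\theta))\,dy\,d\theta\Big|\gtrsim1 .
\]
Replace $(y,\theta)$ by $(y+wp,\theta+w\tau)$ and average with the weight $\beta(p)\beta_1(\tau)$. Linearizing $\gamma$ and freezing $\chi$ costs $O(Nw^2+w)=o(1)$. Hence $\iint\chi(\theta)|\mathcal L(y,\theta)|\,dy\,d\theta\gtrsim1$, where
\[
\mathcal L(y,\theta)=\iint\beta(p)\beta_1(\tau)\prod_kg_k\big(y+\ell_k\gamma(\theta)+w(p+\ell_k\tau T(\theta))\big)\,dp\,d\tau .
\]

For fixed $y,\theta$, integrate first over $\tau$ and over $p$ in a line parallel to $T(\theta)$. We obtain an expression
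\[
\iint F(a)F'(a+\ell'\tau)F''(a+\ell''\tau)\beta_1(\tau)\,da\,d\tau ,
\]
where $F$ comes from $\beta$ and $f_j$, the functions $F',F''$ may be taken bounded with bounded support, and $\ell',\ell''\neq0$. By Fourier inversion and Cauchy--Schwarz, this is $O(\|\widehat F\|_\infty)$. Let $\phi_S$ be $f_j\mathbf 1_S$ rescaled to the unit square. As $\beta$ is smooth, we conclude that
\[
|\mathcal L(y,\theta)|\lesssim\sum_{S\subseteq B(y,Cw)}\M_{T(\theta)}(\phi_S).
\]
Integrating, and using that the curvature does not vanish,
\[
w^2\sum_S\int_{S^1}\M_u(\phi_S)\,du\gtrsim1 .
\]
There are $O(w^{-2})$ terms, and each is bounded. So Claim 1 follows from Lemma \ref{lem-lines}.

\smallskip
\noindent{\bf Claim 2.} \emph{We may assume that on each square $f_j(y)=a_{j,S}\,\e(\xi_{j,S}\cdot y)$, where $|a_{j,S}|\le1$ and $|\xi_{j,S}|\lesssim N$.}

We replace the three functions one at a time. Let
\[
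D(y)=\mathbf 1_B(y)\int\prod_{k\ne j}f_k(y+\ell_kt)\,d(\sigma*\psi_{1/N})(t).
\]
A constant multiple of $\overline D$ is admissible. If $f_j$ is replaced by a function $g$ supported in $B$, the value of $\Lambda^N$ is $\int gD$. Taking $g=f_j$ shows that $\|D\|_2\gtrsim1$. So Claim 1 applies with this multiple of $\overline D$ in place of $f_j$. It gives $\gtrsim w^{-2}$ squares $S$, and frequencies $\xi_S$, with $|\int_SD(y)\e(\xi_S\cdot y)\,dy|\gtrsim|S|$. Summing over these squares,
\[
\sum_S|S||\xi_S|\lesssim\sum_S\|\nabla(D\mathbf 1_S)\|\lesssim N+w^{-1}\lesssim N .
\]
Hence $|\xi_S|\lesssim N$ for at least half of them. On those squares let $g(y)=a_S\e(\xi_S\cdot y)$, with $|a_S|=1$ chosen so that $\int_SgD>0$, and let $g=0$ elsewhere. Then $g$ is admissible and $\int gD\gtrsim1$. This proves Claim 2.

\smallskip
Let $\xi_j(y)=\xi_{j,S}$ for $y\in S$, and $\xi_j=0$ outside $B$. Put $w'=N^{-3/4}$. Outside a set of $y$ of measure $O(w'/w)=o(1)$, we have
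\[
f_j(y+h)=f_j(y)\,\e(\xi_j(y)\cdot h)\qquad\text{for all }|h|\lesssim w' .
\]
Moreover $\psi_{1/N}$ has mass $o(1)$ outside $B(0,w')$. In the integral defining $\Lambda^N$, replace $(x,\theta)$ by $(x+w'p,\theta+w'\tau)$, average and linearize as before. Writing
\[
\xi=\xi_0(y_0)+\xi_1(y_1)+\xi_2(y_2),\qquad\zeta=\xi_1(y_1)+v\,\xi_2(y_2),
\]
we find that $\Lambda^N(f_0,f_1,f_2)$ equals
\[
\iint\chi(\theta)\prod_jf_j(y_j)\;\widehat\psi(-\zeta/N)\,\widehat\beta(-w'\xi)\,\widehat\beta_1(-w'\zeta\cdot T(\theta))\,dx\,d\theta+o(1).
\]
Consequently, on a set of $(x,\theta)\in B\times I$ of measure $\gtrsim1$,
\[
N/2\le|\zeta|\le2N,\qquad|\xi|+|\zeta\cdot T(\theta)|\le N^{4/5}.
\]

Define the bounded maps $\eta_j=\xi_j/(c_jN)$, and evaluate each $\eta_j$ at $y_j$. Then
\[
\xi/N=(\eta_2-\eta_0)-v(\eta_1-\eta_0),\qquad \zeta/N=v(\eta_2-\eta_1).
\]
So \eqref{eq-system} holds on this set with $\eps=O(N^{-1/5})$ and $s=\zeta\cdot n(\theta)/(v(v-1)N)$, and $|s|\asymp1$. This contradicts Theorem \ref{teo-system}.
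\end{proof}

\subsection{All scales of frequencies}

Theorem \ref{teo-one} comes with no rate, and it only applies to functions that vary at scale $1/N$. Nevertheless, orthogonality allows us to sum over all scales. Let $\sigma^h$ be the translate of $\sigma$ by $h$.

\begin{theorem}\label{teo-cont}
We have
\[
\Lambda_{\sigma^h}(f_0,f_1,f_2)-\Lambda_\sigma(f_0,f_1,f_2)\longrightarrow0\qquad\text{as }h\to0,
\]
uniformly over measurable functions with $|f_j|\le1$ such that $f_0$ is supported in a unit square.
\end{theorem}

\begin{proof}
For $|h|\le1$, only the values of the $f_j$ in a set of bounded diameter matter. So we may work on a fixed large torus $\R^2/L\Z^2$, over which $x$ is integrated. By approximation, we may assume that the $f_j$ are trigonometric polynomials bounded by $1$. We will prove that
\begin{equation}\label{eq-tail}
\sum_{N>N_0}|\Lambda^N(f_0,f_1,f_2)|\longrightarrow0\qquad\text{uniformly as }N_0\to\infty,
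\end{equation}
where $N$ and $N_0$ are powers of $2$. This suffices. Indeed, translating $\sigma$ amounts to translating $f_1$ and $f_2$, so \eqref{eq-tail} also applies to $\sigma^h$. The remaining parts $\sigma*\Phi_{1/N_0}$ and $\sigma^h*\Phi_{1/N_0}$ differ by $O(N_0|h|)$ in $L^1$.

Let $\sum_{m\in\Z^2}\varphi(\cdot-m)=1$ be a smooth partition of unity with $0\le\varphi\le 1$ supported in $B(0,1)$. Let $a>0$ be a small constant. For each $N$ and each disc $Q=B(aNm,aN)$, let $f_{j,Q}$ be the result of applying to $f_j$ the Fourier multiplier $\varphi(\xi/(c_jaN)-m)$. Then $f_j=\sum_Qf_{j,Q}$ and $\|f_{j,Q}\|_\infty\lesssim1$.

Characters with frequencies $c_j\eta_j$ contribute to $\Lambda^N$ only if
\[
\eta_2-\eta_0=v(\eta_1-\eta_0),\qquad N/2\le|v(\eta_2-\eta_1)|\le2N .
\]
In that case the $\eta_j$ are at mutual distances $\asymp N$. Call $(Q_0,Q_1,Q_2)$ \emph{relevant} if it contains such a triple $(\eta_0,\eta_1,\eta_2)$. If $a$ is small, the doubled discs $2Q_j$ of a relevant triple are disjoint, and their union has diameter at most $bN$, for a constant $b$. For each $N$, a point belongs to the discs of $O(1)$ relevant triples.

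\smallskip
\noindent{\bf Claim 1.} \emph{There is a function $\varpi(N)\to0$ such that, for every relevant triple and every ordering $i,j,k$ of the indices,}
\[
|\Lambda^N(f_{0,Q_0},f_{1,Q_1},f_{2,Q_2})|\le\varpi(N)\,\|f_{i,Q_i}\|_2\,\|f_{j,Q_j}\|_2\,\|f_{k,Q_k}\|_4 .
\]

Let $P_j$ be a smooth multiplier adapted to $c_j\cdot2Q_j$ and equal to $1$ on $c_jQ_j$. These operators are uniformly bounded on every $L^p$. Consider the form $\Lambda^N(P_0g_0,P_1g_1,P_2g_2)$. By the $L^{3/2}\to L^3$ estimate, it is uniformly bounded on $L^{3/2}\times L^{3/2}\times L^\infty$, with the factors in any order.

Its norm on $L^\infty\times L^\infty\times L^\infty$ tends to zero. To see this, fix $\eta^*\in Q_0$, regard $P_jg_j$ as a function on $\R^2$, and multiply it by $\e(-c_j\eta^*\cdot y)$. By \eqref{eq-c}, this does not change the integrand. The new functions are bounded and have spectrum in a disc of radius $O(N)$ about the origin, so they are $O(N)$-Lipschitz. Restrict the first one to a fundamental domain, and the other two to a fixed larger square. Since $\psi_{1/N}$ has mass $o(1)$ outside the unit disc, the error is $o(1)$. Now Theorem \ref{teo-one} applies.

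Claim 1 follows by multilinear Riesz--Thorin interpolation, because
\[
(\tfrac12,\tfrac12,\tfrac14)=\tfrac9{16}(\tfrac23,\tfrac23,0)+\tfrac3{16}(\tfrac23,0,\tfrac23)+\tfrac3{16}(0,\tfrac23,\tfrac23)+\tfrac1{16}(0,0,0).
\]

\smallskip
Let $\mu=\sum_j\sum_\xi|\widehat{f_j}(\xi)|^2\delta_{\xi/c_j}$, a measure of mass $O(1)$. Then
\[
\|f_{j,Q}\|_2\lesssim\mu(Q)^{1/2},\qquad\|f_{j,Q}\|_4\lesssim\mu(Q)^{1/4}.
\]
For each relevant triple, choose $k$ with $\mu(2Q_k)$ maximal. By Claim 1, the triple contributes $\lesssim\varpi(N)\sum_{i\ne k}\mu(Q_i)\,\mu(2Q_k)^{1/4}$. Write $\mu(Q_i)$ as an integral over $\eta\in Q_i$. Then \eqref{eq-tail} is a consequence of the next claim.

\smallskip
\noindent{\bf Claim 2.} \emph{For every $\eta\in\R^2$, the sum of $\mu(2Q_k)^{1/4}$, over all $N$ and all relevant triples with $\eta\in Q_i$ for some $i\ne k$, is $O(1)$.}

Put $m(\rho)=\mu(B(\eta,\rho))$. For such a triple we have $B(\eta,aN)\subseteq2Q_i$, and hence
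\[
m(bN)\ge\mu(2Q_i)+\mu(2Q_k)\ge2\,m(aN),\qquad\mu(2Q_k)\le m(bN).
\]
Split the values of $N$ that occur into $O(1)$ classes, in each of which consecutive ratios exceed $b/a$. Along each class the bounded quantity $m(bN)$ at least doubles at every step. So $\sum m(bN)^{1/4}=O(1)$, and Claim 2 follows.
\end{proof}

\section{Progressions of every large size}\label{sec-density}

By Theorem \ref{teo-cont}, we may replace $\sigma$ by a smooth density. It remains to compare different smooth densities along a lacunary sequence of scales.

\subsection{Gaps on a curve}

In the next two lemmas, $f:\R^2\to[0,1]$ is measurable and supported in $[0,1]^2$. The first lemma is the averaging argument of Varnavides \cite{Var}.

\begin{lemma}\label{lem-roth}
Let $\phi\ge0$ be integrable and bounded below by a positive constant on the unit disc. For each $\delta>0$ there is $c_*>0$ such that $\Lambda_{\phi_r}(f)\ge c_*$ whenever $\int f\ge\delta$ and $0<r\le1$.
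\end{lemma}

\begin{proof}
The set $F=\{f\ge\delta/2\}$ has measure at least $\delta/2$. Let $B=B(0,3+|v|)$ and $\delta'=\delta/(4|B|)$, and let $K$ be given by the theorem of Ajtai and Szemer\'edi for $\delta'$. Choose $x\in B$ and $t\in B(0,r/K)$ uniformly at random. The set
\[
\{(l,m)\in\{0,\dots,K-1\}^2:\ x+(l+mv)t\in F\}
\]
has expected density at least $2\delta'$. So, with probability at least $\delta'$, its density is at least $\delta'$, and it contains points $(l,m)$, $(l+k,m)$, $(l,m+k)$ with $k\ne0$. Some fixed $(l,m,k)$ works with probability at least $\delta'/(2K^3)$. The substitution $x'=x+(l+mv)t$, $t'=kt$ now shows that the pairs $(x',t')$ with $|t'|\le r$ and $x',x'+t',x'+vt'\in F$ have measure $\gtrsim_\delta r^2$.
\end{proof}

\begin{lemma}\label{lem-canc}
Let $g$ be real, smooth and compactly supported, with $\int g=0$. If $r_{j+1}\le r_j/2$ for all $j$, then $\sum_{j=1}^J|\Lambda_{g_{r_j}}(f)|\le C_g\sqrt J$.
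\end{lemma}

\begin{proof}
Let $B_jf(x)=\int f(x+t)f(x+vt)g_{r_j}(t)\,dt$. It is enough to prove that $\|\sum_j\pm B_jf\|_2^2\lesssim J$ for all choices of signs. This follows if, for each $j$,
\begin{equation}\label{eq-orth}
\sum_{i\ge j}|\langle B_if,B_jf\rangle|\lesssim1 .
\end{equation}

Take a smooth partition of unity $(\chi_S)$ adapted to the grid of squares of side $r_j$, so that $\|\widehat{\chi_S}\|_1\lesssim1$. Let $f_S$ be the restriction of $f$ to the concentric dilate $CS$. If $C$ is large, then $B_if=B_if_S$ on the support of $\chi_S$ for all $i\ge j$. We have
\[
\widehat{B_if_S}(\xi)=\int\widehat{f_S}(\xi_1)\,\widehat{f_S}(\xi-\xi_1)\,\widehat g\big(-r_i(\xi_1+v(\xi-\xi_1))\big)\,d\xi_1 .
\]
Since $\widehat g(0)=0$, the sum $\sum_i|\widehat g(r_i\,\cdot)|$ is bounded. So, by Cauchy--Schwarz,
\[
\sup_\xi\sum_i|\widehat{B_if_S}(\xi)|\lesssim\|f_S\|_2^2 .
\]
By Young's inequality we also have $\|\widehat{B_jf_S}\|_1\lesssim r_j^{-2}\|f_S\|_2^2\lesssim1$. Parseval's identity now gives
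\[
\sum_{i\geq j}\Big|\int\chi_S\,B_if\,B_jf\Big|\lesssim\|f_S\|_2^2 .
\]
Summing over $S$ proves \eqref{eq-orth}.
\end{proof}

We first obtain a quantitative statement in the unit square.

\begin{theorem}\label{teo-lac}
For every $\delta>0$ there are $J\in\N$ and $c>0$ with the following property. Let $f:\R^2\to[0,1]$ be measurable and supported in $[0,1]^2$, with $\int f\ge\delta$. Let $r_1,\dots,r_J\in(0,1]$ satisfy $r_{j+1}\le r_j/2$. Then $\Lambda_{\sigma_{r_j}}(f)\ge c$ for some $j$.
\end{theorem}

\begin{proof}
Let $\phi$ be a smooth compactly supported probability density that is positive on the closed unit disc, and let $c_*$ be given by Lemma \ref{lem-roth}. For small enough $\eps=\eps(\delta)$ we have
\[
|\Lambda_{\sigma_r}(f)-\Lambda_{(\sigma*\phi_\eps)_r}(f)|\le c_*/3\qquad\text{for all }0<r\le1 .
\]
Indeed, split the range of $x$ into $O(r^{-2})$ squares of side $r$ and rescale each of them. By Theorem \ref{teo-cont}, averaged over $h$ with the weight $\phi_\eps$, each square contributes $r^2\cdot o(1)$ as $\eps\to0$.

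Now apply Lemma \ref{lem-canc} to $g=\sigma*\phi_\eps-\phi$. If $J=J(\delta)$ is large, there is $j$ with $|\Lambda_{g_{r_j}}(f)|\le c_*/3$. For this $j$ we get $\Lambda_{\sigma_{r_j}}(f)\ge c_*/3$.
\end{proof}

\begin{theorem}\label{teo-curve}
Let $d\ge2$, and let $\Gamma$ be a non-exceptional analytic arc in a two dimensional subspace of $\R^d$. Let $E\subseteq\R^d$ be measurable, with positive upper Banach density. Then there is $\lambda_0$ such that, for every $\lambda\ge\lambda_0$, the set $E$ contains a progression with gap in $\lambda\Gamma$.
\end{theorem}

\begin{proof}
Choose linear coordinates in which the subspace is $\R^2\times\{0\}$, and let $\gamma$ be a subarc of $\Gamma$ as in Section 2. Let $\delta>0$ be smaller than the upper Banach density of $E$ in these coordinates, and let $J$ be given by Theorem \ref{teo-lac}.

If the statement fails, there are $\lambda_1,\dots,\lambda_J$ with $\lambda_{j+1}\le\lambda_j/2$ such that $E$ has no progression with gap in any $\lambda_j\Gamma$. Take a cube of side $R\ge\lambda_1$ in which $E$ has density at least $\delta$. By Fubini's theorem, $E$ has density at least $\delta$ in some square section of the cube parallel to the subspace. Rescale this section to the unit square, and apply Theorem \ref{teo-lac} with $r_j=\lambda_j/R$. We obtain a progression in $E$ with gap in some $\lambda_j\Gamma$, a contradiction.
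\end{proof}

\subsection{Gaps measured in a norm}

By Theorem \ref{teo-curve}, a norm has the progression property as soon as one central planar section of its unit sphere contains a non-exceptional analytic arc. In the other direction, we recall Bourgain's example \cite{Bou}.

\begin{remark}\label{rem-bourgain}
Suppose that $\|\cdot\|$ comes from an inner product. By \eqref{eq-c},
\[
\sum_jc_j\|x+v_jt\|^2=v(v-1)\|t\|^2 .
\]
The set of $x$ for which $\|x\|^2$ is within $\eps$ of an integer has positive density. If $\eps$ is small, it contains no progression with $v(v-1)\|t\|^2\in\Z+\frac12$. So such a norm does not have the progression property. This includes all norms on $\R$.
\end{remark}

\begin{corollary}\label{cor-lp}
Let $d\ge2$ and $1\le p\le\infty$. The $\ell^p$ norm on $\R^d$ has the progression property if and only if $p\notin\{1,2,\infty\}$.
\end{corollary}

\begin{proof}
The case $p=2$ is Remark \ref{rem-bourgain}. For $p=1$ and $p=\infty$, all distances in $\Z^d+[0,1/(4d)]^d$ are within $1/4$ of an integer.

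For the other values of $p$, we show that the arc $t_1^p+t_2^p=1$, $t_1,t_2>0$, is not exceptional. Suppose that it is. Then $A=(a_{ij})$ and $b$ satisfy
\[
(a_{11}t_1+a_{12}t_2+b_1)\,t_2^{p-1}=(a_{21}t_1+a_{22}t_2+b_2)\,t_1^{p-1}
\]
on the arc. Divide by $t_1^p$ and put $t_2/t_1=e^{z}$. For all real $z$,
\[
a_{11}e^{(p-1)z}+a_{12}e^{pz}-a_{21}-a_{22}e^{z}=\big(b_2-b_1e^{(p-1)z}\big)\,(1+e^{pz})^{1/p}.
\]
If $b\ne0$, then $(1+e^{pz})^{1/p}$ extends to a meromorphic function on $\mathbb C$. This is impossible, since its logarithmic derivative has residue $1/p\notin\Z$ at $z=i\pi/p$. So $b=0$. The exponents $p-1$, $p$, $0$, $1$ are distinct, and so $A=0$ as well. Now Theorem \ref{teo-curve} applies.
\end{proof}

\begin{corollary}\label{cor-analytic}
Let $\|\cdot\|$ be a norm on $\R^d$ that is real analytic on $\R^d\setminus\{0\}$. It has the progression property if and only if it does not come from an inner product.
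\end{corollary}

\begin{proof}
One direction is Remark \ref{rem-bourgain}. If the norm does not come from an inner product, then the parallelogram law fails on some two dimensional subspace. The unit circle of this subspace is a closed regular analytic curve that is not an ellipse.

Suppose that an arc of this curve is exceptional. By analyticity, a non-zero affine vector field is tangent to the whole curve. Its flow is a non-trivial one-parameter group of affine maps preserving the unit disc of the subspace. These maps preserve the John ellipse of the disc, so they form the rotation group of an inner product. Hence the curve is an ellipse, a contradiction. The result follows from Theorem \ref{teo-curve}.
\end{proof}

\begin{remark}
Our proof does not give explicit bounds for $J$ and $c$ in Theorem \ref{teo-lac}, because Theorem \ref{teo-system} is proved by compactness. It leaves open the exceptional arcs that do not lie on conics, such as logarithmic spirals: there the system \eqref{eq-system} has linear solutions, and one would have to use that frequencies are gradients of phases. We have also not treated progressions of length four or more, for which local characters would have to be replaced by objects of higher degree.
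\end{remark}

\begin{thebibliography}{99}

\bibitem{AS} M. Ajtai and E. Szemer\'edi, Sets of lattice points that form no squares, \emph{Studia Sci. Math. Hungar.} 9 (1974), 9--11.

\bibitem{Bou} J. Bourgain, A Szemer\'edi type theorem for sets of positive density in $\R^k$, \emph{Israel J. Math.} 54 (1986), 307--316.

\bibitem{Chr} M. Christ, On trilinear oscillatory integral inequalities and related topics, arXiv:2007.12753.

\bibitem{CDR} M. Christ, P. Durcik and J. Roos, Trilinear smoothing inequalities and a variant of the triangular Hilbert transform, \emph{Adv. Math.} 390 (2021).

\bibitem{CMP} B. Cook, \'A. Magyar and M. Pramanik, A Roth-type theorem for dense subsets of $\R^d$, \emph{Bull. Lond. Math. Soc.} 49 (2017), 676--689.

\bibitem{DK} P. Durcik and V. Kova\v{c}, A Szemer\'edi-type theorem for subsets of the unit cube, \emph{Anal. PDE} 15 (2022).

\bibitem{DKR} P. Durcik, V. Kova\v{c} and L. Rimani\'c, On side lengths of corners in positive density subsets of the Euclidean space, \emph{Int. Math. Res. Not.} (2018).

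\bibitem{FKY} K. Falconer, V. Kova\v{c} and A. Yavicoli, The density of sets containing large similar copies of finite sets, \emph{J. Anal. Math.} 148 (2022).

\bibitem{FM} K. Falconer and J. Marstrand, Plane sets with positive density at infinity contain all large distances, \emph{Bull. Lond. Math. Soc.} 18 (1986), 471--474.

\bibitem{Fed} H. Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem{FKW} H. Furstenberg, Y. Katznelson and B. Weiss, Ergodic theory and configurations in sets of positive density, in \emph{Mathematics of Ramsey theory}, Springer, 1990, 184--198.

\bibitem{Haj} P. Haj{\l}asz, On approximate differentiability of functions with bounded deformation, \emph{Manuscripta Math.} 91 (1996), 61--72.

\bibitem{IY} A. Iosevich and A. Yavicoli, The geometric case of the Erd\H{o}s Similarity Conjecture. A human exposition of the OpenAI proof, arXiv:2611.02454.

\bibitem{Kel} T. Keleti, Construction of one-dimensional subsets of the reals not containing similar copies of given patterns, \emph{Anal. PDE} 1 (2008), 29--33.

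\bibitem{KS} V. Kova\v{c} and A. A. Santos Sep\v{c}i\'c, Near-optimal density theorems for large dilates of large point configurations, arXiv:2604.18544.

\bibitem{LT} M. Lacey and C. Thiele, $L^p$ estimates on the bilinear Hilbert transform for $2<p<\infty$, \emph{Ann. of Math.} 146 (1997), 693--724.

\bibitem{Lit} W. Littman, $L^p$--$L^q$ estimates for singular integral operators arising from hyperbolic equations, \emph{Proc. Sympos. Pure Math.} 23 (1973), 479--481.

\bibitem{Mag} P. Maga, Full dimensional sets without given patterns, \emph{Real Anal. Exchange} 36 (2010/11), 79--90.

\bibitem{Min} G. Minty, Monotone (nonlinear) operators in Hilbert space, \emph{Duke Math. J.} 29 (1962), 341--346.

\bibitem{MY} U. Molter and A. Yavicoli, Small sets containing any pattern, arXiv:1610.03804.

\bibitem{Pel} S. Peluse, On the polynomial Szemer\'edi theorem in finite fields, \emph{Duke Math. J.} 168 (2019), 749--774.

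\bibitem{Sz} E. Szemer\'edi, On sets of integers containing no $k$ elements in arithmetic progression, \emph{Acta Arith.} 27 (1975), 199--245.

\bibitem{Var} P. Varnavides, On certain sets of positive density, \emph{J. London Math. Soc.} 34 (1959), 358--360.

\bibitem{Yav} A. Yavicoli, Large sets avoiding linear patterns, arXiv:1706.08118.

\end{thebibliography}
\end{document}
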